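\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Dbar}{{\mathcal D}}
\newcommand{\Rbar}{{\mathcal R}}
\newcommand{\Had}{{\mathcal H}}
\newcommand{\Xs}{{\mathcal X}}
\newcommand{\Ys}{{\mathcal Y}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Unconditional lower bounds on maximal determinants of binary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $\Dbar(n)$ for the largest determinant of an $n\times n$
$\{\pm1\}$-matrix, and put $\Rbar(n)=\Dbar(n)/n^{n/2}$ and $d=n\bmod 4$.
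Without assuming the Hadamard conjecture, we prove that, as $n\to\infty$,
\[
\Rbar(n)\to 1\;\text{ if }\;d=0,\qquad
\Rbar(n)\to \frac2e\;\text{ if }\;d=2,\;\text{ and}
\]
\[
\Rbar(n)\ge\frac{\sqrt3}{2}\left(\frac2e\right)^{d/2}-o(1)
\;\text{ if }\;d\in\{1,3\}.
\]
This determines $\Dbar(n)$ asymptotically for even $n$. It also shows that
$\Rbar(n)$ is bounded below by a positive absolute constant, and that the
conjecture $\Rbar(n)\ge1/2$ of Rokicki \emph{et al} holds for all
sufficiently large~$n$. The previous bound $(\pi e/2)^{-d/2}$, due to Brent,
Osborn and Smith, required a Hadamard matrix of order $n-d$. For $d=3$ we also
give an infinite family of matrices that attains Ehlich's upper bound
asymptotically.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{sign matrix} is a matrix with entries in $\{\pm1\}$. Let $\Dbar(n)$
denote the largest determinant of a sign matrix of order $n$, and let
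$\Rbar(n):=\Dbar(n)/n^{n/2}$. Hadamard's inequality~\cite{Hadamard} says that
$\Rbar(n)\le1$, with equality exactly when $n$ belongs to the set $\Had$ of
orders of Hadamard matrices. The \emph{Hadamard conjecture} asserts that $\Had$
contains every positive multiple of four. Throughout, $d=n\bmod4$. The upper
bounds of Barba~\cite{Barba}, Ehlich~\cite{Ehlich1,Ehlich2} and
Wojtas~\cite{Wojtas} give
\begin{equation}\label{eq:upper}
\limsup_{n\equiv d\bmod 4}\Rbar(n)\le
\begin{cases}
(2/e)^{1/2}&\text{if } d=1,\\
2/e&\text{if } d=2,\\
2\cdot11^3\,7^{-7/2}e^{-3/2}&\text{if } d=3.
\end{cases}
\end{equation}

The best general lower bounds are those of Brent, Osborn and Smith~\cite{BOS};
see the recent survey~\cite[\S5.2]{EKLO}. By adding a random border to a
Hadamard matrix of order $h\ge4$, they showed that
\begin{equation}\label{eq:BOS}
\Rbar(h+k)>\left(\frac{2}{\pi e}\right)^{k/2}
\left(1-k^2\left(\frac{\pi}{2h}\right)^{1/2}\right)\qquad(k\ge1).
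\end{equation}
The last factor can be dropped if $k\le3$, or~\cite{BOS2} if $h$ is large and
is the greatest Hadamard order not exceeding $h+k$. The Hadamard conjecture
would therefore give $\Rbar(n)>0.1133$. The gaps in $\Had$ are known to be
$n^{o(1)}$ (see Lemma~\ref{lem:g}), which gives
$\Rbar(n)\ge\exp(-n^{o(1)})$. To our knowledge, no constant lower bound has
been proved unconditionally.

Two other approximations to the Hadamard conjecture have appeared recently.
Young~\cite{Young} constructed $n-O(n^{3/4})$ mutually orthogonal sign vectors
of length $n$ whenever $4\mid n$. Alexeev, Jasper and Mixon~\cite{AJM}
constructed sign matrices of every large order with condition number at most
$1+n^{-\alpha}$, for any fixed $\alpha<17/92$. Neither statement bounds
$\Rbar(n)$ away from zero.

We outline our bounds here; all of them are unconditional.
Theorem~\ref{thm:zero} gives
\begin{equation}\label{eq:main0}
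\Rbar(n)\ge1-n^{-1/73+o(1)}\;\text{ if }\;d=0,
\end{equation}
and Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:main}
\Rbar(n)=\frac2e+o(1)\;\text{ if }\;d=2,\qquad
\Rbar(n)\ge\frac{\sqrt3}{2}\left(\frac2e\right)^{d/2}\!\!-o(1)
\;\text{ if $d$ is odd.}
\end{equation}
Thus the bounds of Hadamard and of Ehlich and Wojtas are asymptotically sharp
along the whole of their residue classes. The smallest constant
in~\eqref{eq:main} exceeds $0.546$, so the conjecture $\Rbar(n)\ge1/2$ of
Rokicki \emph{et al}~\cite{Rokicki} can fail for only finitely many~$n$.

In \S\ref{sec:border} we show how to combine many Hadamard matrices of nearly
equal orders into one nearly orthogonal sign matrix, whose order is the sum of
their orders. The starting point is Craigen's method of
weaving~\cite{CraigenWeave}. In \S\ref{sec:zero} we choose the orders so that
their sum is a given multiple of four. As in~\cite{Young}, Paley matrices are
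used to reach the right residue class modulo a power of two. In
\S\ref{sec:dup} we treat $d>0$. Informally, we repeat a row of a Hadamard
matrix, which multiplies the volume by $\sqrt2$. We then spread the resulting
linear dependence over many rows, so that one new column removes it
efficiently. The lower bounds follow in \S\ref{sec:bounds}, and
\S\ref{sec:numerics} compares them with earlier ones.

For odd $n$ we fall short of an asymptotic formula, but we do determine the
upper limit. Barba's bound is attained infinitely often, by a construction of
Brouwer~\cite{Brouwer}. For $d=3$, the best known infinite family reached about
$0.48$ of Ehlich's bound~\cite{BEHO,EKLO}. Theorem~\ref{thm:Ehlich} replaces
$0.48$ by $1-o(1)$, so equality holds in every case of~\eqref{eq:upper}.

\section{The bordering construction}\label{sec:border}

We write $H_k$ for a Hadamard matrix of order $k$, and $\|\cdot\|$ for the
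Frobenius norm. If $B$ is a square matrix of order $b$ with singular values
$\sigma_i\sqrt b$, we define
\[
\Delta(B):=\min_{Q\text{ orthogonal}}\|b^{-1/2}B-Q\|
=\Bigl(\sum_i(\sigma_i-1)^2\Bigr)^{1/2}.
\]
A determinant is affine in each entry, so matrices with entries in $[-1,1]$
may be used to bound $\Dbar(n)$ from below.

\subsection{A supply of Hadamard orders}

The two lemmas of this subsection are known. The first refines
Craigen's asymptotic existence theorem~\cite{Craigen}. We include a proof,
adapted from Young~\cite[\S3]{Young}, who draws on work of Mark~\cite{Mark} and
Kolpakov~\cite{Kolpakov}.

\begin{lemma}\label{lem:g}
There is a power of two $g=g(n)$, with $4\le g\le n^{o(1)}$, such that every
positive multiple of $g$ not exceeding $n$ belongs to $\Had$.
\end{lemma}
\begin{proof}
Golay pairs exist in all lengths $2^i10^j$~\cite{Turyn}. The ratio of
consecutive numbers of this form tends to~$1$, so the greedy algorithm writes
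any positive integer up to $n$ as a sum of $o(\log n)$ of them. Let $w\le n$ be
odd and $l=(w-1)/2$. Using Golay pairs and at most one sequence of length one,
we obtain $o(\log n)$ polynomials $f$, with nonzero coefficients $\pm1$, whose
sets of exponents partition $\{1,\dots,l\}$ and which satisfy
$\sum_f f(z)f(z^{-1})=l$.

Let $z$ be the negacyclic shift matrix of order $2w$, so $z^{2w}=-I$. Let
$U_1,\dots,U_m$ be the matrices $z^w$, $f(z)-f(z^{-1})$ and
$z^w(f(z)+f(z^{-1}))$. They commute and are skew-symmetric, their supports
partition the off-diagonal positions, and $\sum_i U_iU_i^T=(2w-1)I$. Take
anticommuting symmetric signed permutation matrices $P_1,\dots,P_m$ of order
$2^m$ (Kronecker products of real Pauli matrices). Then
$(I+\sum_i U_i\otimes P_i)(I\otimes H_{2^m})$ is a Hadamard matrix of order
$2^{m+1}w$. Since $m=o(\log n)$ uniformly in $w$, the lemma follows by
doubling.
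\end{proof}

\begin{lemma}\label{lem:Paley}
Let $x$ be sufficiently large, and let $g$ be a power of two with
$4\le g\le x^{1/100}$. Every class modulo $g$ that consists of multiples of
four contains an element of $\Had\cap[x,x+x^{3/5}]$.
\end{lemma}
\begin{proof}
We use the prime number theorem for progressions in short
intervals~\cite[Corollary~3.1]{TZ}. When the modulus $g$ is a power of two
there is no exceptional zero, and the theorem implies the following. For fixed
$\ve>0$, large $x$, and $gx^{7/12+\ve}\le y<x$, every odd class modulo $g$
contains a prime in $(x-y,x]$. Since $3/5-1/100>7/12$, we can find a prime $p$
with $p+1$ in the required class and interval. Then $p\equiv3\bmod4$, so
$p+1\in\Had$ by Paley's construction~\cite{Paley}.
\end{proof}

\subsection{Details of the construction}\label{subsec:details}

Let $u,u'\in\Had$ and $r=uu'$. Divide the rows of an $r\times r$ array into $u$
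\emph{row bands} of size $u'$, and its columns into $u'$ \emph{column bands} of
size $u$. A \emph{tile} is a matrix $xy^T$, where $x\in\R^r$ is $\pm1$ on one
row band and zero elsewhere, and $y\in\R^r$ is $\pm1$ on one column band and
zero elsewhere. Suppose we are given tiles $x_py_p^T$ with disjoint supports,
such that the $x_p$ are mutually orthogonal and so are the $y_p$. There are at
most $r$ such tiles.

Fix a positive integer $t$. To each tile attach a sign matrix
\[
B_p=\begin{bmatrix}A_p&U_p\\ V_p&W_p\end{bmatrix}
\]
of order $t+c_p$, where $A_p$ has order $t$ and $c_p\ge0$. Put
\[
S=\sum_p x_py_p^T\otimes A_p,\qquad \delta=\sum_p c_p,\qquad n=rt+\delta.
\]
We shall give $S$ a border of width $\delta$. Each band of the array determines
a band of $S$, which is $t$ times as large. The columns of $x_p\otimes U_p$ are
$\pm1$ on one row band of $S$ and zero elsewhere; we call them \emph{spare
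columns} of that band. Similarly, the rows of $y_p^T\otimes V_p$ are
\emph{spare rows} of a column band.

If all row bands have equally many spare columns, then $H_u$ can be used to
combine them into sign columns. The following device allows the numbers to
differ. Call a set of $\gamma$ columns \emph{closed} if, up to sign, every
nonzero row of the matrix that they form is a row of one fixed Hadamard matrix
$H_\gamma$. Closed sets of rows are defined in the same way. For example,
$H_\gamma\otimes H_k$ has a closed set of $\gamma$ columns and a closed set of
$\gamma$ rows. If $B_p$ has this form and $c_p\ge\gamma$, then, after
reordering its rows and columns, it supplies $\gamma$ closed spare columns and
$\gamma$ closed spare rows.

A \emph{reservoir} of spare columns consists of a closed set of $\gamma_i$
spare columns in the $i$-th row band, for $1\le i\le u$, together with a sign
matrix $E$ of order $\Gamma=\sum_i\gamma_i$. Its \emph{cost} is
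\[
\Delta(E)^2+\sum_i\frac{(\gamma_i-\bar\gamma)^2}{\bar\gamma},
\qquad\text{where }\bar\gamma=\Gamma/u.
\]
Reservoirs of spare rows are defined analogously. We say that the data are
\emph{admissible} if, after removing at most two disjoint reservoirs of spare
columns, all row bands have the same number of spare columns left, and if the
corresponding condition holds for spare rows. In that case we define
\begin{equation}\label{eq:eps}
\ve:=\sum_p\Delta(B_p)^2+\frac1t\sum_p c_p^2
+(\text{total cost of the reservoirs}).
\end{equation}

\subsection{Properties of the construction}

Let $\Xs\subseteq\R^{rt}\oplus\R^\delta$ be the sum of $\R^\delta$ and the
spaces $x_p\otimes\R^t$. Define $\Ys$ in the same way, using the $y_p$.

\begin{lemma}\label{lem:border}
Suppose that the data are admissible and $\ve\le1$. There are sign matrices
$U,V,W$, and a matrix $Q$ of order $n$ that maps $\Ys$ isometrically onto $\Xs$
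and vanishes on $\Ys^\perp$, such that
\[
\left\|\,n^{-1/2}\begin{bmatrix}S&U\\V&W\end{bmatrix}-Q\,\right\|^2=O(\ve).
\]
The implied constant is absolute.
\end{lemma}
\begin{proof}
Identify $\R^\delta$ with $\bigoplus_p\R^{c_p}$, and define isometric
embeddings $L_p$, $N_p$ of $\R^t\oplus\R^{c_p}$ in $\R^n$ by
\[
L_p(\xi,\eta)=(x_p\otimes\xi/\sqrt{u'},\,\eta),\qquad
N_p(\xi,\eta)=(y_p\otimes\xi/\sqrt{u},\,\eta).
\]
The images of the $L_p$ are mutually orthogonal and span $\Xs$. Likewise for
the $N_p$ and $\Ys$. We have
\[
M_0:=\sqrt r\sum_p L_pB_pN_p^T=
\begin{bmatrix}S&\sqrt u\,U_0\\ \sqrt{u'}\,V_0&\sqrt r\,W_0\end{bmatrix},
\]
where $U_0$ consists of the spare columns, $V_0$ consists of the spare rows,
and $W_0=\bigoplus_pW_p$.

Let $Q_p$ attain the minimum in the definition of $\Delta(B_p)$, and put
$Q_0=\sum_p L_pQ_pN_p^T$. The numbers $\theta_p=(r(t+c_p)/n)^{1/2}$ satisfy
\[
|\theta_p-1|\le|\theta_p^2-1|\le|c_p-\delta/r|/t.
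\]
Also $c_p\le t$, since $\ve\le1$, and
$\sum_p(c_p-\delta/r)^2\le\sum_p c_p^2$, since there are at most $r$ tiles.
Hence
\[
\|n^{-1/2}M_0-Q_0\|^2\le
2\sum_p\bigl(\theta_p^2\Delta(B_p)^2+(t+c_p)(\theta_p-1)^2\bigr)=O(\ve).
\]

Next we find a matrix $T$ of order $\delta$, within $O(\sqrt\ve)$ of an
orthogonal matrix, such that $U:=\sqrt u\,U_0T$ is a sign matrix. Split the
spare columns outside the reservoirs into groups containing one column from
each band. On each group let $T$ act as $u^{-1/2}H_u$. This is orthogonal and
produces sign columns. On a reservoir let $T$ act as
\[
u^{-1/2}\Bigl(\bigoplus_iH_{\gamma_i}^{-1}\Bigr)E.
\]
By closedness, every row of the resulting part of $U$ is a row of $E$ or its
negative. The displayed matrix is the product of an orthogonal matrix, the
diagonal matrix $D=\bigoplus_i(\bar\gamma/\gamma_i)^{1/2}I_{\gamma_i}$, and
$\Gamma^{-1/2}E$. Since
\[
\|D-I\|^2=\sum_i(\sqrt{\bar\gamma}-\sqrt{\gamma_i})^2
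\le\sum_i(\gamma_i-\bar\gamma)^2/\bar\gamma,
\]
the matrix $T$ has the required properties. In the same way we find $T'$ such
that $V:=\sqrt{u'}\,T'V_0$ is a sign matrix.

The matrices $T$, $T'$ and $n^{-1/2}M_0$ have bounded operator norms. Therefore
$n^{-1/2}(I\oplus T')M_0(I\oplus T)$ is within $O(\sqrt\ve)$ of the matrix $Q$
obtained from $Q_0$ by multiplying by the corresponding orthogonal matrices.
This $Q$ is an isometry from $\Ys$ onto $\Xs$, extended by zero. It remains to
replace the corner $\sqrt r\,T'W_0T$ by an arbitrary sign matrix $W$. Both have
squared norm $O(r\sum_p c_p^2)=O(n\ve)$, because
$\delta^2\le r\sum_p c_p^2$.
\end{proof}

\section{Orders divisible by four}\label{sec:zero}

If an $n\times m$ sign matrix has singular values
$\sigma_1\sqrt n,\dots,\sigma_m\sqrt n$, then $\sum_i\sigma_i^2=m$.
Consequently
\begin{equation}\label{eq:phi}
\prod_i\sigma_i=\prod_i\phi(\sigma_i),\qquad\text{where }\;
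\phi(\sigma):=\sigma e^{(1-\sigma^2)/2}.
\end{equation}
Note that $\exp(-2(\sigma-1)^2)\le\phi(\sigma)\le1$ for $\sigma\ge1/2$.

\begin{theorem}\label{thm:zero}
For each positive multiple $n$ of four there is a sign matrix $M$ of order $n$
with $\Delta(M)^2\le n^{-1/73+o(1)}$. Consequently
$\Rbar(n)\ge1-n^{-1/73+o(1)}$.
\end{theorem}
\begin{proof}
The second statement follows from the first by~\eqref{eq:phi}. Let $n$ be
large, $v=n^{1/73}$, and $g=g(n)$. We write $X\lesssim Y$ for
$|X|\le Yn^{o(1)}$. The plan is to fill the whole array of
\S\ref{subsec:details} with tiles, and attach a Hadamard matrix to each. One of
these has order congruent to $n$ modulo $g$, and the others have orders
divisible by~$g$.

\smallskip\noindent\emph{The array.}
Let $k=\lceil v^{14}/g\rceil$ and $x=n/(gk)^2\sim v^{45}$. By
Lemma~\ref{lem:Paley} there is $a\in\Had\cap[x,x+x^{3/5}]$ with
$a\equiv n\bmod g$. Let $l\ge0$ be the largest integer such that
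$g^2(k^2-l^2)\ge n/a$. Then $l^2\le k^2(1-x/a)\le k^2x^{-2/5}$, so
$l\lesssim v^5$. Put
\[
u=g(k-l),\qquad u'=g(k+l),\qquad m=n/(uu').
\]
Thus $u,u'\in\Had$, $u\sim u'\sim v^{14}$, and $m\sim v^{45}$. Since
$0\le uu'-n/a<g^2(2l+1)$,
\begin{equation}\label{eq:am}
0\le a-m\lesssim v^{22}.
\end{equation}
For $1\le i\le u$ and $1\le j\le u'$, let $x_{ij}$ be column $j$ of $H_{u'}$
placed on row band $i$, and let $y_{ij}$ be column $i$ of $H_u$ placed on
column band $j$. These tiles fill the array, and $\Xs$ and $\Ys$ will be the
whole space.

\smallskip\noindent\emph{The sizes of the reservoirs.}
By Lemma~\ref{lem:Paley} there are $\gamma_1,\Gamma\in\Had$, both congruent to
$n$ modulo $g$, with $\gamma_1\sim v^{15}$ and
$0\le\Gamma-u\gamma_1\le v^{18}$. Write
$\Gamma-\gamma_1=\gamma_2+\dots+\gamma_u$, where the summands are multiples of
$g$ that differ by at most $g$. Then $\gamma_1-\Gamma/u\lesssim v^4$, and
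$\gamma_i-\Gamma/u\lesssim1$ for $i\ge2$. Next choose
$\widetilde\Gamma\in[\Gamma,\Gamma+ug)$ with
$\widetilde\Gamma\equiv n-\Gamma\bmod ug$. This is a multiple of $g$, so it is
a sum $\tilde\gamma_1+\dots+\tilde\gamma_u$ of multiples of $g$ that differ by
at most $g$.

All the sizes just chosen belong to $\Had$. Taking $E$ to be a Hadamard matrix,
two reservoirs with these sizes have total cost
$\lesssim(v^8+u)/v^{15}\lesssim1/v$. Define
\begin{equation}\label{eq:rho}
\rho_i=\gamma_i+\tilde\gamma_i+(n-\Gamma-\widetilde\Gamma)/u
\qquad(1\le i\le u).
\end{equation}
Then $\sum_i\rho_i=n$ and $\rho_i-n/u\lesssim v^4$. Modulo $g$ we have
$\rho_1\equiv a$, and $\rho_i\equiv0$ for $i\ge2$. Repeat these choices with
$u'$ in place of $u$, to get the sizes of two reservoirs of spare rows, and
numbers $\rho'_1,\dots,\rho'_{u'}$ with the analogous properties.

\smallskip\noindent\emph{The orders.}
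We now find a $u\times u'$ matrix $(b_{ij})$ of Hadamard orders with row sums
$\rho_i$ and column sums $\rho'_j$. Mark the position $(1,1)$. Mark also two
positions in each row $i$, to supply the closed sets of sizes $\gamma_i$ and
$\tilde\gamma_i$, and similarly two positions in each column. Since
$u'-u=o(u)$, we can take the marked positions to be distinct, with $O(1)$ of
them in each row and column, and all satisfying $|i-j|\le u/100$.

We prescribe $b_{11}=a$. At a position that is to supply a closed set of size
$\gamma$, we prescribe the least multiple of $g\gamma$ that is at least
$m+\gamma$. This value exceeds $m$ by $\lesssim v^{15}$.

Start from the real matrix with entries $\rho_i/u'+\rho'_j/u-m=m+O(1)$, which
has the required row and column sums. For each marked position $(i,j)$, choose
an interval $I\not\ni i$ of rows and an interval $J\not\ni j$ of columns, each
of length $\lfloor u/10\rfloor$, such that $(I\cup\{i\})\times(J\cup\{j\})$
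contains no other marked position. This is possible because the marked
positions lie near the diagonal. Add the multiple of
\[
(\ee_i-\one_I/|I|)(\ee_j-\one_J/|J|)^T
\]
that gives the entry $(i,j)$ its prescribed value. These corrections preserve
the row and column sums. By~\eqref{eq:am}, their total effect on an unmarked
entry is
\[
\lesssim v^{22}/u+(v^{22}+uv^{15})/u^2\lesssim v^8.
\]

If we subtract $a$ from the $(1,1)$ entry and divide by $g$, then all marked
entries, row sums and column sums become integers. In a real matrix with
integer row and column sums, each entry can be replaced by its floor or its
ceiling so that these sums are preserved~\cite{Baranyai}. Rounding in this way,
we obtain $(b_{ij})$ with the required sums and marked entries. Its unmarked
entries are multiples of $g$ and satisfy $b_{ij}-m\lesssim v^8$.

\smallskip\noindent\emph{Conclusion.}
Put $t=\min b_{ij}$ and $c_{ij}=b_{ij}-t$. Since $m$ is the mean of the
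$b_{ij}$, we have $0\le m-t\lesssim v^8$ and $uu't+\sum c_{ij}=n$. Let $B_{ij}$
be a Hadamard matrix of order $b_{ij}$. At a position that supplies a closed
set of size $\gamma$ we take $B_{ij}=H_\gamma\otimes H_{b_{ij}/\gamma}$, noting
that $c_{ij}\ge\gamma$ there. Row band $i$ has $\rho_i-u't$ spare columns.
By~\eqref{eq:rho}, the number outside the two reservoirs is independent of $i$.
The same holds for spare rows, so the data are admissible. Finally,
\[
\frac1t\sum c_{ij}^2\lesssim
\frac{u^2v^{16}+uv^{30}+v^{44}}{v^{45}}\lesssim\frac1v.
\]
Thus $\ve\lesssim1/v$ in~\eqref{eq:eps}, and Lemma~\ref{lem:border} gives the
required matrix.
\end{proof}

\section{The duplication construction}\label{sec:dup}

Our aim in this section is an $n\times(n-d)$ sign matrix whose normalised
singular values are close to $\sqrt2$ ($d$ times) and to $1$ (the rest), and
whose left null space is well correlated with sign vectors.

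\subsection{Twins}

Let $K$ be a Hadamard matrix of order $t$. Let $R_1$, $R_2$ be sets of row
indices that meet in a single index $\omega$, the \emph{pivot}. A \emph{twin}
on $K$ is a pair of Hadamard matrices $K_1$, $K_2$ such that $K_\ell$ agrees
with $K$ in the rows outside $R_\ell$. The rows of $K_\ell$ and of $K$ indexed
by $R_\ell$ then span the same space.

All rows of $K_1+K_2-K$ other than row $\omega$ are sign vectors. Replace row
$\omega$ by two rows, namely row $\omega$ of $K_1$ and row $\omega$ of $K_2$.
This gives a $(t+1)\times t$ sign matrix $\widehat K$. If $\kappa$ is row
$\omega$ of $K$, then the spans belonging to $R_1$ and $R_2$ both contain
$\kappa$ and are otherwise orthogonal, so
\begin{equation}\label{eq:Khat}
\widehat K^T\widehat K=tI+\kappa^T\kappa.
\end{equation}
Thus $t^{-1/2}\widehat K$ has one singular value $\sqrt2$, and its other
singular values are~$1$.

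Let $f_\ell=K_\ell\kappa^T/t$ be the coordinate vector of $\kappa$ with respect
to the rows of $K_\ell$. It is a unit vector supported on $R_\ell$. The left
null space of $\widehat K$ is spanned by a unit vector that agrees, away from
the pivot, with
\[
\zeta:=(f_1-f_2)/\sqrt2.
\]

To make $f_1$ and $f_2$ well spread we use a standard Latin square arrangement,
of the kind found in~\cite{GS,Kharaghani}.

\begin{lemma}\label{lem:spread}
Let $A$ be a Hadamard matrix of order $k$ with rows $A_\alpha$, and let
$b_0,\dots,b_{k-1}$ be mutually orthogonal sign vectors. The span of the $k^2$
vectors $A_\alpha\otimes b_i$ has an orthogonal basis of sign vectors in which
each $A_\alpha\otimes b_i$ has all its coordinates equal to $\pm1/k$.
\end{lemma}
\begin{proof}
Take the vectors $\sum_x A_{\alpha x}\,\ee_x\otimes b_{i+x}$, with subscripts
modulo $k$. They lie in the span and are mutually orthogonal. In the inner
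product of one of them with $A_{\alpha'}\otimes b_{i'}$, exactly one value of
$x$ contributes.
\end{proof}

\begin{lemma}\label{lem:twins}
Fix $a,b\in\Had$ such that $\lambda=b/a$ satisfies $1<\lambda^2<2+\sqrt3$. For
large real $x$ there is a Hadamard matrix $K$ of order $t=x+O(x^{1/4+o(1)})$
with three twins, for which all entries of $f_1$, $f_2$ are $O(t^{-1/2})$, and
whose vectors $\zeta_1,\zeta_2,\zeta_3$ have the following properties. There is
a set $\Omega$ of row indices such that
\[
\sum_{i\in\Omega}|\zeta_1(i)|\sim\sqrt{t/2},\qquad
\sum_{i\notin\Omega}|\zeta_2(i)|\sim\sqrt{t/2},\qquad
\sum_i|\zeta_3(i)|\sim\frac{\lambda+1/\lambda}{2}\sqrt{t/2}.
\]
\end{lemma}
\begin{proof}
Let $g=g(\lceil x\rceil)$, $y=x/(4abg)^2$, $k=\lceil\sqrt y\,\rceil$ and
$j=\lfloor\sqrt{k^2-y}\rfloor$. Then $j=O(y^{1/4})$ and
$0\le k^2-j^2-y\le2j+1$. Put $a_0=bg(k-j)$, $b_0=2ag(k+j)$, and
\[
K=H_4\otimes H_2\otimes H_a\otimes H_b\otimes H_{a_0}\otimes H_{b_0}.
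\]
Its order $t=(4abg)^2(k^2-j^2)$ is as required. We group the factors in two
ways; this only relabels the rows and columns.

First write $K=H_4\otimes A\otimes B$, where $A$ and $B$ have orders
$k_1=2aa_0$ and $k_2=bb_0$. Then $k_1\le k_2$, $k_1\sim k_2$ and $t=4k_1k_2$.
Index the rows by $(i,\alpha,\beta)$, with $0\le i\le3$. An \emph{$A$-line} is
the set of rows obtained by fixing $i$ and $\beta$, and a \emph{$B$-line} is
obtained by fixing $i$ and $\alpha$.

Take a pivot with $i=0$. Let $R_1$ consist of the $A$-line through the pivot
and $k_1-1$ $A$-lines with $i=1$. Let $R_2$ consist of the $B$-line through the
pivot, $k_1-1$ $B$-lines with $i=2$, and $k_2-k_1$ $B$-lines with $i=3$. Then
$R_1\cap R_2$ is the pivot. Lemma~\ref{lem:spread}, applied to $R_1$ and to
$R_2$, gives a twin in which $f_\ell$ has $k_\ell^2$ nonzero entries
$\pm1/k_\ell$. All but $o(t)$ of them lie in the set $\Omega$ of rows with
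$i\in\{1,2\}$. This is the first twin. The second is obtained by interchanging
the values $0\leftrightarrow1$ and $2\leftrightarrow3$ of~$i$.

For the third twin, write $K=H_2\otimes K'$ with
$K'=H_4\otimes A'\otimes B'$, where $A'$ and $B'$ have orders $l_1=ba_0$ and
$l_2=ab_0$. Then $t=8l_1l_2$ and $l_1/l_2\to\lambda^2/2\in(1/2,2)$, so
\begin{equation}\label{eq:fractions}
\frac{4l_1^2}{t}\to\frac{\lambda^2}{4}\,,\qquad
\frac{l_2^2}{t}\to\frac1{4\lambda^2}\,.
\end{equation}
The hypothesis on $\lambda$ says that these two limits have sum less than~$1$.

Take a pivot with $i=0$, and let $\omega'$ be the row of $K'$ beneath it. Choose
$l_2/2$ $B'$-lines of $K'$ with $i=2$; they give $l_2$ $B'$-lines of $K$. Let
$R_2$ consist of $l_2-1$ of these and the $B'$-line of $K$ through the pivot.
By Lemma~\ref{lem:spread} we can arrange that $f_2$ has $l_2^2$ nonzero entries
$\pm1/l_2$.

Let $P$ be the set of rows of $K'$ left after deleting the $l_2/2$ chosen lines
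and all rows, other than $\omega'$, of the $B'$-line through $\omega'$. Let
$R_1$ consist of the $2|P|$ rows of $K$ above $P$. Again $R_1\cap R_2$ is the
pivot. The set $P$ contains the $A'$-line through $\omega'$, and all
$2l_2\ge l_1$ of the $A'$-lines with $i\in\{1,3\}$. By Lemma~\ref{lem:spread},
the span of the rows in $P$ has an orthogonal basis of sign vectors in which
row $\omega'$ has $l_1^2$ nonzero coordinates $\pm1/l_1$. Let $Y$ have these
basis vectors as its rows.

We have $|P|=(t-l_2^2)/2-l_2+1$, which exceeds $2l_1^2$
by~\eqref{eq:fractions}. So we can permute the rows of $Y$ to get a matrix $Y'$
in which those $l_1^2$ coordinates have moved to a disjoint set of positions.
The rows of
\[
\begin{bmatrix}Y&Y'\\Y&-Y'\end{bmatrix}
\]
are orthogonal and span the same space as the rows of $K$ in $R_1$. Use them to
define $K_1$. Then $f_1$ has $4l_1^2$ nonzero entries $\pm1/(2l_1)$. Hence
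$\sum_i|\zeta_3(i)|\sim(2l_1+l_2)/\sqrt2$, and~\eqref{eq:fractions} completes
the proof.
\end{proof}

\subsection{Combining twins and adjusting the order}

We must use several twins at once, and leave room for a border. For this we
use the familiar operation of modifying a quadratic bent function on an affine
subspace (compare~\cite{Carlet}).

Put $s=25$, $q=2^s$, and $G=\F_2^s\times\F_2^s$. For $z=(z',z'')$ and
$\xi=(\xi',\xi'')$ in $G$, define
\[
\psi(z)=(-1)^{z'\cdot z''},\qquad
\chi_\xi(z)=(-1)^{\xi'\cdot z''+\xi''\cdot z'}.
\]
We regard $\chi_\xi$ as a column vector. For $C\subseteq G$, let $M_C$ be the
symmetric matrix of order $q^2$ whose $(z,w)$ entry is $\psi(z+w)$ if
$z+w\in C$, and $0$ otherwise.

A \emph{face} is a subset of $G$ defined by fixing, for each $i\le s$, exactly
one of the coordinates $z'_i$, $z''_i$. If $C$ is a face, or $C=G$, then
\begin{equation}\label{eq:eigen}
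M_C\chi_\xi=\begin{cases}q\,\psi(\xi)\chi_\xi&\text{if }\xi\in C,\\
0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the eigenvalue is $\sum_{z\in C}\psi(z)\chi_\xi(z)$. This factors over
$i$, and the case $s=1$ is immediate.

We need eight faces, $C_{\nu1}$, $C_{\nu2}$ for $1\le\nu\le3$, and $F_1$,
$F_2$. The \emph{partners} $C_{\nu1}$ and $C_{\nu2}$ are to meet in a single
point $\xi_\nu$, the other $25$ pairs are to be disjoint, and $F_1$, $F_2$ are
to fix $z'$. To find them, assign one index $i$ to each of the $25$ pairs, and
let the two faces of that pair fix $z'_i$ at different values. Make the
remaining choices so that, for every $i$, partners fix different coordinates,
and $F_1$, $F_2$ both fix $z'_i$.

Take as row and column bands the $q$ sets on which $z'$ is constant. Then each
of $M_{F_1}$, $M_{F_2}$ is a sum of $q$ tiles, one in each row band and one in
each column band. For a tile $x_py_p^T$ of $M_{F_k}$ and any $\xi\in F_k$, the
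vectors $x_p$ and $y_p$ are, up to sign, restrictions of $\chi_\xi$ to bands.
By~\eqref{eq:eigen}, the $q$ vectors $x_p$ belonging to $F_k$ form an
orthogonal basis for the span of $\{\chi_\xi:\xi\in F_k\}$, and so do the
$y_p$. Hence the $2q$ tiles satisfy the conditions of \S\ref{subsec:details},
with $u=u'=q$.

\begin{lemma}\label{lem:assemble}
Let $n=h+d$, where $4\mid h$ and $1\le d\le3$, and let $n\to\infty$. Suppose
that $K$ is a Hadamard matrix of order $t$, with $h-q^2t\sim h^{1/3}$, and that
we are given $d$ twins on $K$ for which all entries of $f_1$, $f_2$ are
$O(t^{-1/2})$. Let $\zeta_1,\dots,\zeta_d$ be their vectors. Then there are an
$n\times h$ sign matrix $X$ and a real matrix $X^*$ such that:
\begin{enumerate}
\item[\rm(i)] $\|n^{-1/2}X-X^*\|=o(1)$;
\item[\rm(ii)] $X^*$ has $d$ singular values $\sqrt2$, and its other singular
values are $1$;
\item[\rm(iii)] the left null space of $X^*$ has an orthonormal basis within
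$o(1)$ of the vectors $q^{-1}\chi_{\xi_\nu}\otimes\zeta_\nu$,
$1\le\nu\le d$, padded with zeros.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $(K_{\nu1},K_{\nu2})$ for the twins and $\omega_\nu$ for their pivots.
Put $Z_\xi=0$ for $\xi\in F_1\cup F_2$, and for other $\xi$ put
\[
Z_\xi=K+\sum_{\nu\le d,\ \ell:\ \xi\in C_{\nu\ell}}(K_{\nu\ell}-K).
\]
Thus $Z_{\xi_\nu}=K_{\nu1}+K_{\nu2}-K$ for $\nu\le d$, and every other nonzero
$Z_\xi$ is a Hadamard matrix. Define
\[
S_0=(M_G-M_{F_1}-M_{F_2})\otimes K
+\sum_{\nu\le d,\ \ell}M_{C_{\nu\ell}}\otimes(K_{\nu\ell}-K).
\]
The $(z,w)$ block of $S_0$ is $\psi(z+w)Z_{z+w}$. By~\eqref{eq:eigen}, the
space $\chi_\xi\otimes\R^t$ is invariant under $S_0$, which acts on it as
$q\psi(\xi)Z_\xi$.

\smallskip\noindent\emph{Adding the border.}
We attach matrices to the $2q$ tiles so that the border has width
$\delta=h-q^2t$, which is a multiple of four. Let $g=g(n)$. By
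Lemmas~\ref{lem:g} and~\ref{lem:Paley} there is a multiple $\gamma$ of $g$ with
$\gamma\sim h^{1/10}$ and $\gamma,\gamma+4\in\Had$. Let $t+c$ be the least
multiple of $g\gamma(\gamma+4)$ with $c\ge\gamma+4$. Then $4\mid c$ and
$c=o(\delta)$. To each tile of $F_1$ attach a Hadamard matrix
$H_\gamma\otimes H_{\gamma+4}\otimes H_k$ of order $t+c$. It can supply a
closed set of spare columns of either size $\gamma$ or $\gamma+4$, and
independently a closed set of spare rows of either size.

Write $\delta-qc$ as a sum of $q$ numbers, each equal to $c'$ or $c'+4$, where
$4\mid c'$. Use these as the values $c_p$ for the tiles of $F_2$, and attach to
those tiles the matrices of orders $t+c_p$ given by Theorem~\ref{thm:zero}. In
each band, whether of rows or of columns, take a closed set of size
$\gamma+c_p-c'$, where $p$ is the tile of $F_2$ in that band. This leaves
$c+c'-\gamma$ spare columns, or spare rows, in every band. For the matrices $E$
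of the two reservoirs use Theorem~\ref{thm:zero} again. The data are
admissible, and $\ve=o(1)$ because $q$ is fixed.

Let $M$ be the sum of $S_0\oplus0$ and the bordered matrix of
Lemma~\ref{lem:border}. It has order $h$. Since $\delta=o(\sqrt n)$, we have
\[
\|n^{-1/2}M-M^*\|=o(1),\qquad\text{where }\;
M^*=\frac{S_0\oplus0}{q\sqrt t}+Q.
\]
Here $\Xs=\Ys$ is the sum of $\R^\delta$ and the spaces $\chi_\xi\otimes\R^t$
with $\xi\in F_1\cup F_2$. So $M^*$ is the orthogonal direct sum of an isometry
of $\Xs$ and the matrices $\pm t^{-1/2}Z_\xi$ with $\xi\notin F_1\cup F_2$.

\smallskip\noindent\emph{The pivot rows.}
All rows of $M$ are sign vectors, except possibly the rows $(z,\omega)$ with
$z\in G$ and $\omega$ a pivot. For each distinct pivot $\omega$, replace these
$q^2$ rows, in both $M$ and $M^*$, by the rows
\[
[\xi,\omega]:=q^{-1}\sum_{z\in G}\chi_\xi(z)\cdot\text{row}(z,\omega)
\qquad(\xi\in G).
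\]
This is an orthogonal transformation. Consider the first $q^2t$ entries of the
new row $[\xi,\omega]$ of $M$. If $\xi\in F_k$, they are
$\sum_p\pm y_p^T\otimes(\text{row $\omega$ of }A_p)$, summed over the tiles of
$F_k$, and this is a sign vector. Otherwise they are
$\psi(\xi)\chi_\xi^T\otimes(\text{row $\omega$ of }Z_\xi)$, which is a sign
vector unless $(\xi,\omega)=(\xi_\nu,\omega_\nu)$ for some $\nu\le d$.

Replace each row $[\xi_\nu,\omega_\nu]$ of $M$ by the two rows
\[
\psi(\xi_\nu)\chi_{\xi_\nu}^T\otimes(\text{row $\omega_\nu$ of }K_{\nu\ell})
\qquad(\ell=1,2),
\]
padded with $\delta$ zeros. Make the same replacement in $M^*$, with these rows
divided by $q\sqrt t$, and call the result $X^*$. Finally, set the last
$\delta$ entries of all the new rows of $M$ equal to $1$, and call the result
$X$. This last step changes $O(\delta)$ entries, each by $O(1)$, so (i) holds.

In passing from $M^*$ to $X^*$, the direct summand $\pm t^{-1/2}Z_{\xi_\nu}$
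has been replaced by $\pm t^{-1/2}\widehat K$ for the $\nu$-th twin, and the
other summands are unchanged. Hence (ii) follows from~\eqref{eq:Khat}. Each of
the $d$ new summands has a unit left null vector. It differs from
$q^{-1}\chi_{\xi_\nu}\otimes\zeta_\nu$ only in the $O(1)$ coordinates belonging
to pivots, where both vectors are $O(t^{-1/2})$. This proves (iii).
\end{proof}

\section{Lower bounds for the remaining orders}\label{sec:bounds}

The following lemma turns a rectangular matrix into a determinant bound.

\begin{lemma}\label{lem:complete}
Let $X$, $X^*$ satisfy {\rm(i)} and {\rm(ii)} of Lemma~\ref{lem:assemble}, and
let the columns of $N$ be an orthonormal basis for the left null space of
$X^*$. For any $n\times d$ matrix $U$ with entries in $[-1,1]$,
\[
\Rbar(n)\ge(2/e)^{d/2}\,\bigl|\det(n^{-1/2}N^TU)\bigr|-o(1).
\]
\end{lemma}
\begin{proof}
Let $\sigma_i$ be the singular values of $n^{-1/2}X$. By Mirsky's
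inequality~\cite{Mirsky}, the Euclidean distance between the ordered lists of
singular values of two matrices is at most the Frobenius distance between the
matrices. Thus~\eqref{eq:phi} gives
$\prod_i\sigma_i\to\phi(\sqrt2)^d=(2/e)^{d/2}$.

We have $\|n^{-1/2}N^TX\|=o(1)$, and all $\sigma_i\ge1/2$ for large $n$. Hence
$N$ is within $o(1)$ of a matrix $N'$ whose columns are an orthonormal basis
for the left null space of $X$. The lemma follows from
\[
|\det[X\;\,U]|=n^{n/2}\Bigl(\prod_i\sigma_i\Bigr)
\bigl|\det(n^{-1/2}N'^{\,T}U)\bigr|,
\]
since $\|n^{-1/2}U\|\le\sqrt d$.
\end{proof}

We can now prove the bounds~\eqref{eq:main}.

\begin{theorem}\label{thm:main}
As $n\to\infty$, we have $\Rbar(n)\to2/e$ if $n\equiv2\bmod4$, and
\[
\Rbar(n)\ge
\begin{cases}
\sqrt{3/(2e)}-o(1)&\text{if } n\equiv1\bmod4,\\[2pt]
\sqrt{6/e^3}-o(1)&\text{if } n\equiv3\bmod4.
\end{cases}
\]
\end{theorem}
\begin{proof}
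Let $h=n-d$. Fix $\lambda$ as in Lemma~\ref{lem:twins}, and apply that lemma
with $x=(h-h^{1/3})/q^2$. Then $h-q^2t\sim h^{1/3}$. We apply
Lemma~\ref{lem:assemble} to the third twin if $d=1$, to the first two if $d=2$,
and to all three if $d=3$. (When $d=1$, the third twin is the one attached to
$\xi_1$; we rename this point $\xi_3$.)

Let $s_\nu$ be the vector of signs of $\zeta_\nu$, except that $s_1$ is set to
zero outside $\Omega$ and $s_2$ is set to zero on $\Omega$. Put
$w_\nu=\chi_{\xi_\nu}\otimes s_\nu$, padded with zeros, and let $N_\nu$ be the
null vector of $X^*$ that belongs to $\zeta_\nu$. Distinct characters are
orthogonal, so $n^{-1/2}N_\mu^Tw_\nu\to0$ for $\mu\ne\nu$. Since $n\sim q^2t$,
Lemma~\ref{lem:twins} gives
\[
\frac{N_1^Tw_1}{\sqrt n}\to\frac1{\sqrt2}\,,\qquad
\frac{N_2^Tw_2}{\sqrt n}\to\frac1{\sqrt2}\,,\qquad
\frac{N_3^Tw_3}{\sqrt n}\to\Phi:=\frac{\lambda+1/\lambda}{2\sqrt2}\,.
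\]
The supports of $w_1$ and $w_2$ are disjoint, so $w_1\pm w_2$ have entries in
$[-1,1]$. In Lemma~\ref{lem:complete} take
\[
U=[w_3],\qquad U=[w_1+w_2\;\;\,w_1-w_2],\qquad
U=[w_1+w_2\;\;\,w_1-w_2\;\;\,w_3]
\]
for $d=1,2,3$ respectively. Then $|\det(n^{-1/2}N^TU)|$ tends to $\Phi$, $1$,
$\Phi$ respectively.

By Lemma~\ref{lem:g}, ratios of Hadamard orders are dense in the positive
reals. We may therefore let $\lambda^2$ increase to $2+\sqrt3$, and then
$\Phi\to\sqrt3/2$. This proves the lower bounds. For $d=2$ the matching upper
bound is~\eqref{eq:upper}.
\end{proof}

Since $\Rbar(n)>0$ for every $n$, Theorems~\ref{thm:zero} and~\ref{thm:main}
have the following consequence.

\begin{corollary}\label{cor:half}
We have $\inf_n\Rbar(n)>0$, and $\Rbar(n)>0.546$ for all sufficiently
large~$n$.
\end{corollary}

For a sparse set of orders with $d=3$ we can close the remaining gap. The
construction uses the parallel classes of an affine plane, in the manner of
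Dillon's partial spread difference sets~\cite{Dillon}, but with matrices in
place of signs.

\begin{theorem}\label{thm:Ehlich}
If $n=28\cdot4^j+3$ and $j$ is sufficiently large, then
\[
\Dbar(n)\ge\frac{2\cdot11^3}{7^{7/2}}\,(n-3)^{n/2}.
\]
Hence the bound~\eqref{eq:upper} for $d=3$ is an equality.
\end{theorem}
\begin{proof}
Write $J_k$ for the all-ones matrix of order $k$. Let $P$ be the matrix of
order $7$ whose $(x,y)$ entry is the quadratic character of $x-y$ modulo $7$.
Thus $P^T=-P$ and $PP^T=7I-J_7$. The sign matrix
\[
Z=P\otimes(J_4-2I_4)+I_7\otimes J_4
\]
has order $28$ and satisfies
\[
ZZ^T=Z^TZ=4(7I-J_7)\otimes I_4+4I_7\otimes J_4.
\]
The eigenvalues of this matrix are $28$ ($18$ times), $44$ ($6$ times), $16$
(once) and $0$ ($3$ times). Its null space is $\one_7\otimes\one_4^\perp$,
which has an orthogonal basis of three sign vectors.

We claim that $Z$ is a sum of Hadamard matrices. Let $\Lambda$ be the additive
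group generated by the Hadamard matrices of order $28$; these exist by Paley's
construction. Take one such matrix, and negate a row, a column, or both. The
alternating sum of the four matrices shows that $4\ee_i\ee_k^T\in\Lambda$ for
all $i,k$. Next take one whose submatrix in rows $i,i'$ and columns $k,k'$ has
an odd number of negative entries, and swap these rows, these columns, or both.
The alternating sum shows that
$2(\ee_i-\ee_{i'})(\ee_k-\ee_{k'})^T\in\Lambda$. It follows that
$2Y\in\Lambda$ for every integer matrix $Y$ with even row and column sums.

Every row and column of $Z$ has $12$ negative entries, and every row and column
of a normalised Hadamard matrix $H$ has $0$ or $14$. So we may take
$Y=(Z-H)/2$, and the claim follows.

The number of summands is odd, since the entries of $Z$ are odd. By adding
cancelling pairs we can write $Z=\sum_{\ell=0}^kK_\ell$, with $K_\ell$
Hadamard, for $k=2^j$ and every large $j$. Number the parallel classes of the
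affine plane of order $k$ from $0$ to $k$. Let $N_\ell$ be the $\{0,1\}$-matrix
of order $k^2$ that records whether two points lie on a common line of class
$\ell$, and put
\[
S=\sum_{\ell=0}^k N_\ell\otimes K_\ell.
\]
Each diagonal block of $S$ is $Z$, and each other block is one of the $K_\ell$.
So $S$ is a sign matrix of order $h=28k^2=n-3$.

The matrix $N_\ell/k$ is the orthogonal projection onto the functions that are
constant on the lines of class $\ell$. After removing the constant functions,
these $k+1$ spaces decompose $\one^\perp$ orthogonally. Thus $S$ is an
orthogonal direct sum of $kZ$ and copies of the matrices $kK_\ell$. In
particular, $S$ and $S^T$ have the same null space, spanned by the three
orthogonal columns of a sign matrix $U$. The singular values of
\[
h^{-1/2}\begin{bmatrix}S&U\\U^T&0\end{bmatrix}
\]
are $(11/7)^{1/2}$ ($6$ times), $(4/7)^{1/2}$ (once), and $1$ otherwise. Their
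product is $2\cdot11^3/7^{7/2}$. The last statement follows from
$(1-3/n)^{n/2}\to e^{-3/2}$.
\end{proof}

\section{Numerical comparisons}\label{sec:numerics}

Table~\ref{tab:compare} lists the limiting constants, truncated to four decimal
places. The column for~\cite{BOS} assumes that $n-d\in\Had$. The other columns
need no hypothesis.

\begin{table}[ht]
\centering
\caption{Asymptotic bounds on $\Rbar(n)$ for $n\equiv d\bmod4$.}
\label{tab:compare}
\vspace*{8pt}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & Lower bound~\cite{BOS} & Theorems~\ref{thm:zero} and~\ref{thm:main}
& Upper bound\\
\hline
$0$ & $1$ & $1$ & $1$\\
$1$ & $0.4839$ & $0.7428$ & $0.8577$\\
$2$ & $0.2341$ & $0.7357$ & $0.7357$\\
$3$ & $0.1133$ & $0.5465$ & $0.6545$\\
\hline
\end{tabular}
\end{table}

For $d=2$, the proportion of the Ehlich--Wojtas bound that is guaranteed rises
from $1/\pi$ to $1$. For $d=1$ and $d=3$, we reach about $0.866$ of Barba's
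bound and $0.835$ of Ehlich's bound, respectively.

It is natural to conjecture that $\Rbar(n)$ converges to the upper bound in the
two odd classes as well. We have not proved this, and a twin cannot give it for
$d=1$. To see why, take $i\in R_1$ and $j\in R_2$, neither equal to the pivot.
Then $tf_1(i)f_2(j)$ is the inner product of row $i$ of $K_1-K$ with row $j$ of
$K_2-K$, so it is divisible by four. A null vector with entries of constant
modulus would require it to be $\pm2$.

Our thresholds for $n$ are very large, and we have not estimated them. For a
specific order of moderate size, the explicit bounds of~\cite{BOS} remain the
ones to use. In particular, Corollary~\ref{cor:half} leaves finitely many cases
of the conjecture of Rokicki \emph{et al} undecided. Theorem~\ref{thm:zero}
does not produce any new Hadamard orders.

\begin{thebibliography}{99}

\bibitem{AJM}
B. Alexeev, J. Jasper and D. G. Mixon,
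\emph{Asymptotically optimal approximate Hadamard matrices},
arXiv:2511.14653, 2025.

\bibitem{Baranyai}
Zs. Baranyai, On the factorization of the complete uniform hypergraph, in
\emph{Infinite and Finite Sets}, Vol.~I, North-Holland, 1975, 91--108.

\bibitem{Barba}
G. Barba, Intorno al teorema di Hadamard sui determinanti a valore massimo,
\emph{Giorn.\ Mat.\ Battaglini} \textbf{71} (1933), 70--86.

\bibitem{BOS}
R. P. Brent, J. H. Osborn and W. D. Smith, Probabilistic lower bounds on
maximal determinants of binary matrices,
\emph{Australas.\ J.\ Combin.} \textbf{66} (2016), 350--364.

\bibitem{BOS2}
R. P. Brent, J. H. Osborn and W. D. Smith, \emph{Lower bounds on maximal
determinants of binary matrices via the probabilistic method},
arXiv:1402.6817v6, 2016.

\bibitem{Brouwer}
A. E. Brouwer, \emph{An infinite series of symmetric designs},
Report ZW 202/83, Mathematisch Centrum, Amsterdam, 1983.

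\bibitem{BEHO}
P. Browne, R. Egan, F. Hegarty and P. \'O Cath\'ain, A survey of the Hadamard
maximal determinant problem,
\emph{Electron.\ J.\ Combin.} \textbf{28}(4) (2021), \#P4.41.

\bibitem{Carlet}
C. Carlet, Two new classes of bent functions, in \emph{Advances in
Cryptology~-- EUROCRYPT~'93}, LNCS \textbf{765}, Springer, 1994, 77--101.

\bibitem{CraigenWeave}
R. Craigen, The craft of weaving matrices,
\emph{Congr.\ Numer.} \textbf{92} (1993), 9--28.

\bibitem{Craigen}
R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard
matrices, \emph{J.\ Combin.\ Theory Ser.\ A} \textbf{71} (1995), 241--254.

\bibitem{Dillon}
J. F. Dillon, \emph{Elementary Hadamard difference sets}, Ph.D.\ thesis,
University of Maryland, 1974.

\bibitem{EKLO}
R. Egan, I. Kotsireas, S. London and P. \'O Cath\'ain, \emph{Recent progress in
the construction of Hadamard matrices}, arXiv:2610.27175, 2026.

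\bibitem{Ehlich1}
H. Ehlich, Determinantenabsch\"atzungen f\"ur bin\"are Matrizen,
\emph{Math.\ Z.} \textbf{83} (1964), 123--132.

\bibitem{Ehlich2}
H. Ehlich, Determinantenabsch\"atzung f\"ur bin\"are Matrizen mit
$n\equiv3\bmod4$, \emph{Math.\ Z.} \textbf{84} (1964), 438--447.

\bibitem{GS}
J. M. Goethals and J. J. Seidel, Strongly regular graphs derived from
combinatorial designs, \emph{Canad.\ J.\ Math.} \textbf{22} (1970), 597--614.

\bibitem{Hadamard}
J. Hadamard, R\'esolution d'une question relative aux d\'eterminants,
\emph{Bull.\ Sci.\ Math.} \textbf{17} (1893), 240--246.

\bibitem{Kharaghani}
H. Kharaghani, New class of weighing matrices,
\emph{Ars Combin.} \textbf{19} (1985), 69--72.

\bibitem{Kolpakov}
A. Kolpakov, \emph{Hadamard orders in short intervals},
Hexagon 2612.00445v2, 2026 (as cited in~\cite{Young}).

\bibitem{Mark}
J. Mark, \emph{Sparse multi-base representations and asymptotic existence of
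Hadamard matrices}, aiXiv:2611.00465, 2026 (as cited in~\cite{Young}).

\bibitem{Mirsky}
L. Mirsky, Symmetric gauge functions and unitarily invariant norms,
\emph{Quart.\ J.\ Math.} \textbf{11} (1960), 50--59.

\bibitem{Paley}
R. E. A. C. Paley, On orthogonal matrices,
\emph{J.\ Math.\ Phys.} \textbf{12} (1933), 311--320.

\bibitem{Rokicki}
T. Rokicki, I. Kazmenko, J-C. Meyrignac, W. P. Orrick, V. Trofimov and
J. Wroblewski, \emph{Large determinant binary matrices: results from Lars
Backstrom's programming contest}, unpublished report, 2010 (as cited
in~\cite{BOS}).

\bibitem{TZ}
J. Thorner and A. Zaman, Refinements to the prime number theorem for arithmetic
progressions, \emph{Math.\ Z.} \textbf{306} (2024), article~54.

\bibitem{Turyn}
R. J. Turyn, Hadamard matrices, Baumert--Hall units, four-symbol sequences,
pulse compression, and surface wave encodings,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{16} (1974), 313--333.

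\bibitem{Wojtas}
M. Wojtas, On Hadamard's inequality for the determinants of order non-divisible
by~$4$, \emph{Colloq.\ Math.} \textbf{12} (1964), 73--83.

\bibitem{Young}
C. Young, \emph{An asymptotic form of the Hadamard conjecture},
arXiv:2612.12372, 2026.

\end{thebibliography}
\end{document}
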